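\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[thm]
\newtheorem{ex}{Example}[thm]
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\Area{\operatorname{Area}}
\def\Av{\operatorname{Av}}
\def\tr{\operatorname{tr}}
\def\PSL{\operatorname{PSL}}
\def\scrA{{\mathcal A}}
\def\scrB{{\mathcal B}}
\def\scrD{{\mathcal D}}
\def\scrE{{\mathcal E}}
\def\scrF{{\mathcal F}}
\def\scrG{{\mathcal G}}
\def\scrH{{\mathcal H}}
\def\scrK{{\mathcal K}}
\def\scrM{{\mathcal M}}
\def\scrP{{\mathcal P}}
\def\scrQ{{\mathcal Q}}
\def\scrT{{\mathcal T}}
\def\scrW{{\mathcal W}}
\def\scrZ{{\mathcal Z}}
\def\vc{{\mathbf c}}
\def\wa{{\mathsf a}}
\def\wb{{\mathsf b}}
\def\cusp{{\mathfrak a}}

\begin{document}

\title[Quantum limits on surfaces with cusps]{A Liouville component for quantum limits on hyperbolic surfaces with cusps}
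\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quantum limit on a non-compact hyperbolic surface of finite area dominates a fixed positive multiple of Liouville measure. The multiple is an absolute constant, no arithmetic structure is required, and Eisenstein series are covered as well as Maass cusp forms. A definite proportion of the mass of an eigenfunction therefore neither leaks into the cusps nor scars, but becomes uniformly distributed. The proof rests on two uncertainty principles, which compare a wave with itself one Ehrenfest time later.
\end{abstract}

\maketitle

\section{Introduction}

Let $\scrM=\Gamma\backslash\HH$ be a non-compact hyperbolic surface of finite area.\footnote{Cone points are allowed, so $\Gamma$ is any non-uniform lattice in $\PSL(2,\RR)$.} Its geodesic flow is ergodic. The stationary states of the corresponding quantum system are the solutions of
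\begin{equation}\label{eig}
(\Delta+\tfrac14+r^2)\varphi=0,\qquad r>0,
\end{equation}
that are $O(y^{1/2})$ in every cusp. The square integrable ones are the {\em Maass cusp forms}, and the continuous spectrum is furnished by the {\em Eisenstein series} $E_\cusp(\cdot,\frac12+ir)$, one for each cusp $\cusp$; cf.\ \cite{Iw}. {\em Quantum unique ergodicity} \cite{RS} predicts that for normalized cusp forms the measures $|\varphi_j|^2\,d\Area$ converge to normalized area as $r_j\to\infty$. On a non-compact space there are two possible obstructions: mass may concentrate on a null set in phase space, and mass may leak to infinity. Marklof \cite{Ma} showed that leaks do occur in flat billiards with staircase-shaped cusps, unless the eigenvalues cluster in an extreme way. Concentration occurs in almost every stadium \cite{Ha}; see also \cite{LZ}.

For Hecke eigenforms on congruence surfaces both obstructions are absent, by the work of Lindenstrauss \cite{Li} and Soundararajan \cite{So}, and Luo and Sarnak \cite{LS} proved equidistribution of the Eisenstein series of the modular surface. Much less is known without Hecke operators. On compact surfaces, quantum limits have entropy at least $1/2$ \cite{AN} and full support \cite{DJ}. Neither property yields a Liouville component, although entropy bounds do yield one in certain spaces of higher rank \cite{AS}. A cusp is exactly borderline for the entropy method, because escaping mass can carry entropy $1/2$ \cite{ELMV}. The work closest to ours is the recent study by Cohen, Li and Tao \cite{CLT} of escape of mass on general finite-area surfaces, together with the nonlinear uncertainty principle of Cohen and Dyatlov \cite{CD}. We claim no priority for the qualitative statement that some mass stays behind, and do not use these two papers.

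Here we establish a fixed fraction of quantum unique ergodicity on every such surface. Theorem \ref{thm1} in Section \ref{secLeaky} provides an absolute constant $c>0$ for which the following hold, for every $\scrM$ and every open set $\scrA\subset\scrM$.
\begin{itemize}
\item[$\Box$] Any sequence of normalized cusp forms with $r_j\to\infty$ satisfies
\begin{equation}\label{cuspforms}
\liminf_{j\to\infty}\int_\scrA|\varphi_j|^2\,d\Area\geq c\,\frac{\Area(\scrA)}{\Area(\scrM)} .
\end{equation}
\item[$\Box$] Every Eisenstein series satisfies
\begin{equation}\label{eisenstein}
\liminf_{r\to\infty}\frac1{\log r}\int_\scrA|E_\cusp(z,\tfrac12+ir)|^2\,d\Area\geq c\,\frac{\Area(\scrA)}{\Area(\scrM)} .
\end{equation}
\end{itemize}
The order of magnitude in \eqref{eisenstein} is attained on the modular surface \cite{LS}.

We treat the two obstructions separately. Theorem \ref{thm2} shows that leaked mass is always accompanied by a comparable amount of equidistributed mass. Theorem \ref{thm3} shows that the singular part of a limit has mass bounded away from one. Both proofs use the fact that the positions of a quantum particle at times $0$ and $\log r$ behave like conjugate variables. This idea underlies \cite{AN,DZ,DJ}, and the principle that localized mass must be balanced by delocalized mass goes back to the work of Faure and Nonnenmacher \cite{FN} on cat maps. In Theorem \ref{thm2} the gain comes from the curvature of the scattering map of the cusp. Theorem \ref{thm3} requires an uncertainty principle for sets of dimension close to one which need not be porous, so that \cite{BD} does not apply. We prove it by playing a submultiplicative exponent against an inverse theorem, a strategy due to Hochman \cite{Ho} and Shmerkin \cite{Sh}. As in \cite{BD2,CD}, the nonlinearity of M\"obius maps is essential.

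\section{Wave packets}

Let $m$ be the invariant probability measure on $Z=\Gamma\backslash\PSL(2,\RR)$, i.e., Liouville measure. The geodesic flow and the unstable and stable horocycle flows are given by right multiplication with
\begin{equation*}
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
u_x=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad
v_y=\begin{pmatrix}1&y\\0&1\end{pmatrix}.
\end{equation*}
Thus $u_xa_t=a_tu_{xe^t}$ and $v_ya_t=a_tv_{ye^{-t}}$. We denote their generators by $H,U,V$. Gradients and Lipschitz constants refer to a left-invariant metric.\footnote{Throughout, $r$ is large and $C$ denotes absolute constants. The constants implied by $\ll$, $\asymp$ and $O$ may depend on $\Gamma$ and on test functions and parameters that have been fixed. We write $e(x)=e^{2\pi ix}$, and $\nu(\Psi)$ for $\int\Psi\,d\nu$.}

For each cusp choose $\sigma_\cusp$ such that $\sigma_\cusp v_1\sigma_\cusp^{-1}$ generates its stabilizer. The row vectors $\vc=(0,1)\sigma_\cusp^{-1}\gamma$ with $\gamma\in\Gamma$, taken up to sign, will be called {\em cusp vectors}. By Shimizu's lemma, distinct cusp vectors satisfy
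\begin{equation}\label{shimizu}
|\det(\vc,\vc')|\geq1 .
\end{equation}
Hence at most one $\vc$ has $|\vc z|<1$. The {\em height}
\begin{equation*}
h(z)=\max\big\{0,\max_\vc\log|\vc z|^{-2}\big\}
\end{equation*}
is a proper function on $\scrM$, equal to $\log y$ in the usual cusp coordinates. It satisfies $|h(zg)-h(z)|\leq2\log\|g\|$, and the injectivity radius at $z$ is $\gg e^{-h(z)}$.

To treat all solutions of \eqref{eig} at once, we put
\begin{equation*}
\omega=e^{-h/\log r},\qquad \|F\|_\omega^2=\int_Z|F|^2\omega\,dm,
\end{equation*}
and normalize $\|\varphi\|_\omega=1$. Note that $|\nabla\omega|\leq C\omega/\log r$ and
\begin{equation}\label{weight}
C^{-1}\omega(z)\leq\omega(zg)\leq C\omega(z)\qquad\text{if }\|g\|\leq r^2 .
\end{equation}

The principal series acts unitarily on $L^2(\RR)$ by
\begin{equation*}
\pi\begin{pmatrix}a&b\\c&d\end{pmatrix}f(x)=|bx+d|^{-1+2ir}f\Big(\frac{ax+c}{bx+d}\Big).
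\end{equation*}
Let $e_k$ ($k\in\ZZ$) be the orthonormal basis of eigenvectors of the rotation generator $U-V$. The boundary distribution of $\varphi$ \cite{He} defines an equivariant map $\iota$ from smooth vectors to functions on $Z$, with $\iota e_0=\varphi$. Each $\varphi_k=\iota e_k$ is $O(e^{h/2})$, by its Fourier expansion. The raising operator maps $e_k$ to a multiple of $e_{k+1}$ of size at least $(r+|k|)/C$. If $\Psi$ is a function on $\scrM$ with $|\Psi|+|\nabla\Psi|\ll\omega$, an integration by parts therefore gives
\begin{equation}\label{raise}
\Big|\int\Psi\,(|\varphi_{k+1}|^2-|\varphi_k|^2)\,dm\Big|\leq\frac C{r+|k|}\int|\nabla\Psi|\,|\varphi_k\varphi_{k+1}|\,dm .
\end{equation}
The choice $\Psi=\omega$ yields $\|\varphi_k\|_\omega\leq(1+|k|/r)^{C/\log r}$. Since the $\varphi_k$ are orthogonal,
\begin{equation}\label{apriori}
\|\iota f\|_\omega\leq C\|f\|+r^{-10}\|(U-V)f\| .
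\end{equation}
Whenever we use this bound we have $\|(U-V)f\|\leq r^3$, so the last term is negligible.

Fix an even function $\chi\geq0$ in $C_c^\infty(-1,1)$ with $\|\chi\|=1$, and set
\begin{equation*}
\chi_\alpha(x)=\alpha^{-1/2}\chi(x/\alpha),\qquad W_\alpha=\iota\chi_\alpha,\qquad dP_\alpha=|W_\alpha|^2\omega\,dm .
\end{equation*}
This is a version of the microlocal lift \cite{Ze,Li,NV}. We have $|W_\alpha(za_{-t})|=|W_{\alpha e^t}(z)|$. By \eqref{weight}, for any set $\scrE$ and $|t|\leq\log r$,
\begin{equation}\label{shift}
C^{-1}P_{\alpha e^t}(\scrE)\leq P_\alpha\{z:za_t\in\scrE\}\leq CP_{\alpha e^t}(\scrE).
\end{equation}
Call $\alpha$ {\em admissible} if $r^{-19/20}\leq\alpha\leq r^{-1/20}$.

\begin{lem}\label{lemLift}
Let $\Psi$ be real and locally Lipschitz with $|\Psi|+|\nabla\Psi|\leq\omega$, and let $\alpha,\alpha'$ be admissible. Then
\begin{equation*}
\int (H\Psi)|W_\alpha|^2dm\qquad\text{and}\qquad\int\Psi\,(|W_\alpha|^2-|W_{\alpha'}|^2)\,dm
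\end{equation*}
are $O(r^{-1/20})$. If $\Psi$ is a function on $\scrM$, so is $\int\Psi\,(|W_\alpha|^2-|\varphi|^2)\,dm$.
\end{lem}

\begin{proof}
The Casimir operator $H^2+\frac12(UV+VU)$ acts on $W=W_\alpha$ by a real scalar. Pair this equation with $\Psi W$, integrate by parts and take imaginary parts. The terms in which $\Psi$ is not differentiated drop out, leaving
\begin{equation*}
\operatorname{Im}\int\big(H\Psi\cdot HW+\tfrac12U\Psi\cdot VW+\tfrac12V\Psi\cdot UW\big)\overline W\,dm=0 .
\end{equation*}
On $L^2(\RR)$ we have $H=\frac12-ir+x\partial_x$, $U=\partial_x$ and $V=(2ir-1)x-x^2\partial_x$. So \eqref{apriori} gives
\begin{equation*}
\|(H+ir)W\|_\omega\leq C,\qquad\|UW\|_\omega\leq C/\alpha,\qquad\|VW\|_\omega\leq Cr\alpha .
\end{equation*}
Hence the first integral is $O(\alpha+1/(r\alpha))$. It is the derivative of $\int\Psi|W_\alpha|^2dm$ with respect to $\log\alpha$, and the second claim follows.

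For the third, write $\chi_\alpha=\sum c_ke_k$, so that $\int\Psi|W|^2=\sum|c_k|^2\int\Psi|\varphi_k|^2$. By \eqref{raise} the $k$th integral differs from the zeroth by $O(|k|/r+k^2/r^2)$. Finally $\sum k^2|c_k|^2\leq C(1/\alpha+r\alpha)^2$.
\end{proof}

In particular $P_\alpha(Z)=1+o(1)$. Any sequence of solutions with $r_j\to\infty$ has a subsequence along which $P_\alpha$ converges vaguely, uniformly in admissible $\alpha$, to a measure $\mu$. We call $\mu$ a {\em quantum limit}. It is invariant under $a_t$, has mass at most one, and projects to the vague limit of $|\varphi_j|^2dm$ on $\scrM$.

The past and the future of a wave packet are related by an operator of the kind introduced in \cite{DZ}. Assume
\begin{equation}\label{box}
1\leq A,B\leq r^{4/5},\qquad r^{1/10}\leq AB\leq r^{9/10},
\end{equation}
and define $\scrB:L^2[-2A,2A]\to L^2[-2B,2B]$ by
\begin{equation*}
\scrB f(y)=\int e^{iS(x,y)}f(x)\,dx,\qquad S(x,y)=2r\log(1-xy/r).
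\end{equation*}

\begin{lem}\label{lemOp}
{\rm(i)} If $J\subset[-2B,2B]$ is an interval of length $b$, then
\begin{equation*}
\|1_J\scrB1_X\|^2\leq Cb\sup_{|I|=1/b}|X\cap I|,
\end{equation*}
where $I$ runs over intervals. In particular $\|\scrB\|\leq C$.

{\rm(ii)} Fix $\Lambda>0$, and let $L\geq2$ and $L^{-\Lambda}\leq d\leq1$. Let $X^*$ be the $d$-neighbourhood of $X\subset[-A,A]$, and $Y^*$ the $1$-neighbourhood of $Y\subset[-B,B]$. Then
\begin{equation*}
\|1_Y\scrB1_X\|\ll\sup_{|I|=L,\ |J|=L/d}\|1_{Y^*\cap J}\scrB1_{X^*\cap I}\|+L^{-1}.
\end{equation*}
\end{lem}

\begin{proof}
The function
\begin{equation}\label{phase}
\partial_x\big(S(x,y)-S(x,y')\big)=\frac{-2(y-y')}{(1-xy/r)(1-xy'/r)}
\end{equation}
has size comparable to $|y-y'|$, and its $k$th derivative in $x$ is $O(|y-y'|(B/r)^k)$. The analogous statement holds with $x$ and $y$ exchanged.

For (i), take a bump function $\eta\geq1_J$ adapted to $J$. Integration by parts bounds the kernel of $\scrB^*\eta\scrB$ by $Cb(1+b|x-x'|)^{-2}$. Now apply Schur's test.

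For (ii), take $1_X\leq\xi\leq1_{X^*}$ smooth on the scale $d$, and $1_Y\leq\eta\leq1_{Y^*}$ smooth on the scale $1$. Decompose them smoothly into pieces $\xi_i$, $\eta_j$ supported in consecutive overlapping intervals of length $L$ and $L/d$, respectively. Put $T_{ij}=\eta_j\scrB\xi_i$. Then $T_{ij}T_{i'j'}^*=0$ unless $|i-i'|\leq1$. For $|j-j'|\geq3$, integration by parts shows that its norm is $O_k(L^2d^{-1}(L|j-j'|)^{-k})$ for every $k$. The same holds for $T_{ij}^*T_{i'j'}$ with the roles of $i$ and $j$ exchanged. The Cotlar--Stein lemma finishes the proof.
\end{proof}

\begin{prop}\label{propUP}
Let $\alpha,\kappa$ be admissible and such that $A=r\alpha$ and $B=1/\kappa$ satisfy \eqref{box}. Given Borel sets $\scrP,\scrF\subset Z$, put
\begin{equation*}
X_z=\{|x|\leq A:zu_x\in\scrF\},\qquad Y_z=\{|y|\leq B:za_{-\log r}v_y\in\scrP\}.
\end{equation*}
Then
\begin{equation*}
P_\alpha(\scrP)\leq C\,P_\kappa(Z-\scrF)+C\sup_{z\in Z}\|1_{Y_z}\scrB1_{X_z}\|^2+Cr^{-1/5}.
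\end{equation*}
\end{prop}

\begin{proof}
For $|y|\leq B$ let $g_y(x)=\chi_A(x)e^{iS(-x,y)}$. Directly from the definitions,
\begin{equation*}
\|g_y-\pi(v_{y/r})\chi_A\|\leq CAB/r,\qquad\|(\partial_x-2iy)g_y\|\leq C(1/A+AB^2/r).
\end{equation*}
As $\chi_\kappa$ is supported in $[-1/B,1/B]$, it follows that
\begin{equation*}
\int e^{iS(x,y)}\chi_A(x)\,\pi(u_x)\chi_\kappa\,dx=g_y*\chi_\kappa
=\kappa^{1/2}\big(\hat\chi(2\kappa y)\,\pi(v_{y/r})\chi_A+\mathcal R_y\big),
\end{equation*}
where $\hat\chi(\xi)=\int\chi(s)e^{-i\xi s}ds$ and $\|\mathcal R_y\|\leq Cr^{-1/10}$. Apply $\iota$, and put $f_z(x)=\chi_A(x)W_\kappa(zu_x)$. We obtain
\begin{equation*}
\scrB f_z(y)=\kappa^{1/2}\big(\hat\chi(2\kappa y)\,W_A(zv_{y/r})+\iota\mathcal R_y(z)\big),
\end{equation*}
where $|W_A(zv_{y/r})|=|W_\alpha(za_{-\log r}v_y)|$. The invariance of $m$, together with \eqref{weight} and \eqref{apriori}, now gives
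\begin{equation*}
P_\alpha(\scrP)\leq C\int\|1_{Y_z}\scrB f_z\|^2\omega(z)\,dm(z)+Cr^{-1/5}.
\end{equation*}
Split $f_z=1_{X_z}f_z+(1-1_{X_z})f_z$. For the same reasons $\int\|f_z\|^2\omega\,dm\leq C$ and $\int\|(1-1_{X_z})f_z\|^2\omega\,dm\leq CP_\kappa(Z-\scrF)$. Since $\|\scrB\|\leq C$, the claim follows.
\end{proof}

\section{Leaky cusps\label{secLeaky}}

Our main result is the following.

\begin{thm}\label{thm1}
There is an absolute constant $c_0>0$ such that every quantum limit $\mu$, on every non-compact hyperbolic surface of finite area, satisfies $\mu\geq c_0\,m$.
\end{thm}

\begin{remark}
The constant given by the proof is very small. The theorem does not exclude a partial leak or a partial scar, and quantum unique ergodicity remains open.
\end{remark}

\begin{ex}
A cusp form has mean zero on every closed horocycle. By the Poincar\'e inequality, the proportion of its mass above $y=r^2$ is $O(r^{-2})$. Hence $\|\varphi\|_\omega^2\geq(e^{-2}-o(1))\int|\varphi|^2dm$, and Theorem \ref{thm1} implies \eqref{cuspforms}. No choice of basis in the eigenspaces is involved, even when $\Gamma$ is a congruence group.
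\end{ex}

\begin{ex}
Consider the billiard in a non-compact hyperbolic polygon of finite area whose angles are $0$ or submultiples of $\pi$. It is ergodic and has discrete Dirichlet spectrum, and so is a negatively curved counterpart of the domains in \cite{Ma}. Odd reflection turns its eigenfunctions into cusp forms on the double of the polygon, so \eqref{cuspforms} holds for them. This includes the triangles with angles $(\pi/2,\pi/q,0)$, which are non-arithmetic unless $q=3,4,6$.
\end{ex}

\begin{ex}
The constant term of $E_\cusp$ at $\cusp$ has the form $y^{1/2+ir}+s\,y^{1/2-ir}$. The region $1<y<r$ therefore contributes at least $e^{-1}\log r-o(1)$ to $\int|E_\cusp|^2\omega\,d\Area$, and Theorem \ref{thm1} implies \eqref{eisenstein}.
\end{ex}

The first half of the proof of Theorem \ref{thm1} concerns the leaked mass $1-\mu(Z)$.

\begin{thm}\label{thm2}
There is an absolute constant $c_1>0$ such that every quantum limit satisfies $\mu\geq c_1(1-\mu(Z))\,m$.
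\end{thm}

\begin{remark}
The mechanism is as follows. A wave descending from the cusp is confined to a sparse set of stable coordinates. It is thus spread out in the conjugate unstable coordinate, and equidistributes a time $\log r$ later. This can only fail if the wave is then on a longer excursion, and in that case we reverse time.
\end{remark}

\section{Proof of Theorem \ref{thm2}}

Fix $\Phi\in C_c^\infty(Z)$ with $\Phi\geq0$ and $m(\Phi)=1$. We must show that
\begin{equation}\label{goal2}
1-\mu(Z)\leq C\mu(\Phi).
\end{equation}
Write $\Av(z;t,T)=\frac1T\int_t^{t+T}\Phi(za_s)\,ds$. The first lemma combines the non-divergence and thickening arguments of Dani and Margulis.

\begin{lem}\label{lemEq}
For $z\in Z$, $t\geq h(z)+1$ and $T\geq2$,
\begin{equation*}
|\{x\in[0,1]:\Av(zu_x;t,T)\leq3/4\}|\ll T^{-30}.
\end{equation*}
\end{lem}

\begin{proof}
By \cite[Theorem 1.1]{BEG}, for fixed $\Phi_1,\ldots,\Phi_k\in C_c^\infty(Z)$ there is $\delta>0$ such that
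\begin{equation*}
\int\prod_i\Phi_i(za_{t_i})\,dm-\prod_im(\Phi_i)\ll e^{-\delta\min_{i\neq j}|t_i-t_j|}.
\end{equation*}
Put $n=\lfloor\sqrt T\rfloor$. The function $\Av(z;0,T)-1$ is an average over $s$ of the sums $n^{-1}\sum_{i<n}(\Phi(za_{s+iT/n})-1)$. In the $2k$th moment of such a sum, the terms in which some index occurs exactly once are exponentially small in $\sqrt T$, and there are $O(n^k)$ other terms. Hence
\begin{equation}\label{LD}
m\{z:\Av(z;0,T)\leq7/8\}\ll_kT^{-k}\qquad\text{for every }k .
\end{equation}

Next, for each cusp vector write $\vc z=(p,q)$, and consider the interval of $x\in[0,1]$ on which both coordinates of $\vc zu_xa_t=((p+qx)e^{t/2},qe^{-t/2})$ have modulus less than $1/2$. These intervals are disjoint by \eqref{shimizu}. None of them is all of $[0,1]$, because $t\geq h(z)+1$. By linearity in $x$, a proportion $O(e^{-h_0/2})$ of each has $h(zu_xa_t)\geq h_0$. We take $h_0=60\log T$ and discard these points.

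The remaining points $zu_xa_t$ are covered by $O(e^t)$ unit arcs $z'u_{[0,1]}$ with $h(z')\leq h_0+O(1)$. The map $(x,s,y)\mapsto z'u_xa_sv_y$ from $[0,1]^3$ to $Z$ has multiplicity $O(e^{3h_0})$, and varying $s,y$ changes $\Av(\cdot\,;0,T)$ by $O(1/T)$. So \eqref{LD} shows that the exceptional part of each arc has measure $O(e^{3h_0}T^{-k})$. Take $k=210$.
\end{proof}

For a large integer $\ell$ put $T=\ell/100$. Let $\scrD_\ell$ be the set of $z$ for which some $\vc z=(p,q)$ satisfies
\begin{equation*}
|\vc z|\leq e^{-\ell/2},\qquad|p|\geq e^{-\ell/2-2}.
\end{equation*}
These points have height about $\ell$ and are descending, or about to descend. Let $\scrF_\ell$ be the set of $z$ with
\begin{gather}
\Av(z;\ell-3T,T)\leq\tfrac12,\qquad\Av(z;\ell+9T,T)\leq\tfrac12,\label{F1}\\
h(za_{6T})\leq\ell+T,\qquad h(za_{-6T})\leq\ell+T.\label{F2}
\end{gather}

\begin{prop}\label{propExc}
Assume \eqref{box} and $\ell\leq0.7\log r$. For any $z,w\in Z$, the sets $X=\{|x|\leq A:zu_x\in\scrF_\ell\}$ and $Y=\{|y|\leq B:wv_y\in\scrD_\ell\}$ satisfy $\|1_Y\scrB1_X\|\ll\ell^{-10}$.
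\end{prop}

\begin{proof}
If $\vc w=(p,q)$ then $\vc wv_y=(p,q+py)$. So $Y$ is covered by intervals of bounded length, centred at points $-q/p$ with $|p|\leq e^{-\ell/2}$. By \eqref{shimizu} these centres are $e^\ell$-separated. We split $X$ into two parts and apply Lemma \ref{lemOp}(ii) to each, with $L=e^T$.

{\em The part where $h(zu_x)\leq\ell-4T$.} Take $d=e^{-\ell+2T}$. Then $|J|=e^{\ell-T}$, so $Y^*\cap J$ lies in one interval of bounded length. On $X^*$ we have $\Av(zu_x;\ell-3T,T)\leq3/4$. By Lemma \ref{lemEq}, $X^*$ meets every unit interval in a set of measure $O(\ell^{-30})$. Lemma \ref{lemOp}(i) gives the required bound.

{\em The part where $h(zu_x)>\ell-4T$.} Take $d=e^{-\ell-10T}$. Then $|J|=e^{\ell+11T}$ and $|Y^*\cap J|\ll e^{11T}$. If $I$ meets $X^*$, a single cusp vector is short along all of $zu_I$. Write $\vc z=(p,q)$ and $p_x=p+qx$. The lower bound on the height and \eqref{F2} imply
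\begin{equation}\label{pq}
\tfrac12e^{-\ell/2-4T}\leq|p_x|,\,|q|\leq2e^{-\ell/2+2T}\qquad(x\in X^*\cap I).
\end{equation}
Let $I'$ be the subset of $I$ on which \eqref{pq} holds. It consists of at most two intervals.

We have $z=\Gamma\sigma_\cusp\left(\begin{smallmatrix}a&b\\p&q\end{smallmatrix}\right)$ for some $\cusp,a,b$. With $z_\cusp=\Gamma\sigma_\cusp\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, matrix multiplication gives
\begin{equation*}
zu_x=z_\cusp\,u_{-\zeta(x)}\,a_{2\log|p_x|}\,v_{q/p_x},\qquad\zeta(x)=\frac{a+bx}{p+qx},
\end{equation*}
and $z_\cusp u_{-\zeta}$ has period one in $\zeta$. The second condition in \eqref{F1} therefore shows that, for $x\in X^*\cap I$, the number $\zeta(x)$ lies in the periodic set
\begin{equation*}
\scrE=\{\zeta:\Av(z_\cusp u_{-\zeta};t,T)\leq0.6\text{ for some integer }t\in[T/2,14T]\}.
\end{equation*}
By Lemma \ref{lemEq}, the $e^{-15T}$-neighbourhood of $\scrE$ has measure $O(\ell^{-29})$ per period. So there is a periodic function $\beta\geq1_\scrE$ with $\hat\beta(0)\ll\ell^{-29}$ and $\sum_k|\hat\beta(k)|\ll e^{15T}$.

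On $I'$ we have $|\zeta''|=2|q|/|p_x|^3\gg e^{\ell-10T}$. For $y,y'\in J$ the $x$-derivative of \eqref{phase} is $O(e^{\ell+11T}r^{-1/5})$, which is much smaller. Van der Corput's second derivative test thus gives, for $k\neq0$,
\begin{equation*}
\int_{I'}e(k\zeta(x))\,e^{-iS(x,y)+iS(x,y')}dx\ll e^{-\ell/2+5T}.
\end{equation*}
For a unit vector $f$ supported in $Y^*\cap J$ we have $\|f\|_1^2\ll e^{11T}$. Expanding $\beta$ in its Fourier series, we conclude that
\begin{equation*}
\|1_{X^*\cap I}\scrB^*f\|^2\leq\int_{I'}\beta(\zeta(x))|\scrB^*f(x)|^2dx\ll\ell^{-29}+e^{31T-\ell/2}\ll\ell^{-29}.\qedhere
\end{equation*}
\end{proof}

\subsection*{Long excursions}
Define the non-increasing function
\begin{equation*}
\Lambda(s)=\limsup_{j\to\infty}\ \sup_{\alpha\text{ admissible}}P_\alpha\{h\geq s\log r\}.
\end{equation*}
We claim that
\begin{equation}\label{long}
\Lambda(1/600)\leq C\mu(\Phi).
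\end{equation}
Fix $s\in[10^{-3},0.6]$, and put $b_0=s\log r$ and $b_1=b_0+\frac1{200}\log r$. Let $\scrP$ be the union of the sets $\scrD_\ell$ with $b_0-1\leq\ell\leq b_1$.

We first bound the mass above $b_0$ by the mass of $\scrP$. Where $h>0$, let $(p,q)$ be the short vector $\vc z$ and $\theta=(q^2-p^2)/(p^2+q^2)$. Then $Hh=\theta$ and $H\theta=\theta^2-1$. Let $f$ be the continuous function which vanishes on $[0,b_0]$, is linear on $[b_0,b_1]$, and equals $-e^{-h/\log r}\log r$ for $h\geq b_1$. Its slope on $[b_0,b_1]$ is $-\lambda$, with $100\leq\lambda\leq200$. Let $g$ be continuous, constant on $[0,b_0]$, of slope $2\lambda$ on $[b_0,b_1]$, and zero beyond. For $\Psi=f(h)\theta+g(h)$ we have
\begin{equation*}
H\Psi=f'\theta^2+g'\theta-f\,(1-\theta^2).
\end{equation*}
This vanishes for $h<b_0$ and is at least $\omega$ for $h>b_1$. In between it is at least $\lambda\theta(2-\theta)$, which is $\geq75$ if $\theta\geq1/2$ and $\geq-600$ always. The points with $b_0\leq h\leq b_1$ and $\theta<1/2$ belong to $\scrP$. Since $|\Psi|+|\nabla\Psi|\leq C\omega\log r$, Lemma \ref{lemLift} yields
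\begin{equation}\label{flux}
P_\alpha\{h\geq b_0\}\leq CP_\alpha(\scrP)+o(1).
\end{equation}

Now apply Proposition \ref{propUP} with $\alpha=r^{-9/10}$, $\kappa=r^{-3/4}$ and $\scrF=\bigcap\scrF_\ell$, where $\ell$ runs over the same range. By Proposition \ref{propExc} the operator norm tends to zero. It remains to estimate $P_\kappa(Z-\scrF)$.

If \eqref{F1} fails for some $\ell$, then $\int_0^{1.1b_1}\Phi(za_t)\,dt\geq C^{-1}\log r$. The number $\kappa e^t$ is admissible for these $t$. By \eqref{shift} and Markov's inequality, this event has measure at most $C\mu(\Phi)+o(1)$. If \eqref{F2} fails for some $\ell$, then it fails for the smallest one, because $h$ is $1$-Lipschitz along the flow. By \eqref{shift} this event has measure at most $C\Lambda(1.005s)+o(1)$. Combining these bounds with \eqref{flux}, and using Lemma \ref{lemLift} to pass to other values of $\alpha$, we get
\begin{equation}\label{rec}
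\Lambda(1.001s)\leq C\mu(\Phi)+C\Lambda(1.005s).
\end{equation}

For $s=0.6$ the last term can be omitted. Indeed, suppose $y\in Y_z$, and let $\vc za_{-\log r}v_y=(p,q)$ be the corresponding short vector. Then for all $|x|\leq A$,
\begin{equation*}
|\vc zu_x|\asymp r^{1/2}|p|,\qquad r^{0.19}\ll r^{1/2}|p|\ll r^{0.2}.
\end{equation*}
By \eqref{shimizu}, $h(zu_x)\leq0.4\log r+O(1)$, so \eqref{F2} holds automatically at $zu_x$. Hence we may define $\scrF$ by \eqref{F1} alone without changing $1_{Y_z}\scrB1_{X_z}$. Starting from this case, an absolutely bounded number of applications of \eqref{rec} proves \eqref{long}.

\subsection*{Short excursions}
Fix a large integer $\ell_0$ and put $\ell_1=\lfloor\frac1{250}\log r\rfloor$. Define
\begin{gather*}
\scrH=\{z:h(za_t)\geq\ell_1\text{ for some }|t|\leq8\ell_1\},\\
\Phi^*(z)=\sup_{0<s\leq9\ell_1}\frac1{2s}\int_{-s}^s\Phi(za_t)\,dt,\qquad
\scrG=\{z\notin\scrH:\Phi^*(z)\leq\tfrac1{3600}\}.
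\end{gather*}
For $z\in\scrG$, let $\ell(z)$ be the largest integer $\ell\leq\ell_1$ such that $h(za_t)\geq\ell$ for some integer $|t|\leq7\ell$. Then $\ell(z)<\ell_1$, and for $\ell_0\leq\ell<\ell_1$ the following hold.
\begin{itemize}
\item[(a)] If $\ell(z)=\ell$, then $za_t\in\scrD_\ell$ for some integer $|t|\leq7\ell$.
\item[(b)] If $\ell(z)\leq\ell$, then $za_t\in\scrF_\ell$ for all $|t|\leq7\ell$.
\end{itemize}
For (a), take $t$ as in the definition and let $\vc za_t=(p,q)$ be the short vector. Maximality gives $h(za_{t+2})<\ell+1$. Thus $e^2p^2+e^{-2}q^2>e^{-\ell-1}$, which forces $|p|\geq e^{-\ell/2-2}$. For (b), the averages in \eqref{F1} are at most $1800\,\Phi^*(z)$. If \eqref{F2} failed, the height at some integer time of modulus at most $7\ell+6T+1$ would exceed $\ell+T-1$. This contradicts $\ell(z)\leq\ell$.

Take $\alpha=r^{-9/10}e^\tau$ and $\kappa=r^{-1/10}e^\tau$ with $0\leq\tau\leq\ell_1$. Apply the Hardy--Littlewood maximal inequality along each orbit, integrate, and use \eqref{shift}. This shows that for a suitable $\tau$ the set $\{\Phi^*>1/3600\}$ has measure at most $C\mu(\Phi)+o(1)$ under both $P_\alpha$ and $P_\kappa$. If $z\in\scrH$, then $h(za_{k\ell_1})\geq\ell_1/2$ for some integer $|k|\leq8$. So \eqref{long} gives the same bound for $\scrH$. Hence
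\begin{equation}\label{Gc}
P_\alpha(Z-\scrG)+P_\kappa(Z-\scrG)\leq C\mu(\Phi)+o(1).
\end{equation}

We now use Proposition \ref{propUP} with $\scrF=\scrG$ and $\scrP=\{z\in\scrG:\ell(z)\geq\ell_0\}$. Partition $X_z$ and $Y_z$ into sets $X_\ell$ and $Y_\ell$ according to the value of $\ell(\cdot)$. Then
\begin{equation*}
1_{Y_z}\scrB1_{X_z}=\sum_{\ell\geq\ell_0}\big(1_{Y_\ell}\scrB1_{X_{\leq\ell}}+1_{Y_{<\ell}}\scrB1_{X_\ell}\big).
\end{equation*}
Flowing by $a_t$ amounts to the substitution $(x,y)\mapsto(xe^t,ye^{-t})$. This preserves $S$, and \eqref{box} remains valid for $|t|\leq7\ell_1$. So (a), (b) and Proposition \ref{propExc} show that the first operator in the sum has norm $O(\ell^{-9})$.

For the second we reverse time. Right multiplication by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ preserves $h$ and $\ell(\cdot)$, exchanges $a_t$ with $a_{-t}$ and $u_x$ with $v_{-x}$, and replaces $\Phi$ by another function of the same kind. Since $S(x,y)=S(-y,-x)$, the second operator also has norm $O(\ell^{-9})$.

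Proposition \ref{propUP} and \eqref{Gc} now give
\begin{equation*}
P_\alpha\{h\geq\ell_0\}\leq P_\alpha(\scrP)+P_\alpha(Z-\scrG)\leq C\mu(\Phi)+O(\ell_0^{-1})+o(1).
\end{equation*}
As $\{h\leq\ell_0\}$ is compact, the left hand side is at least $1-\mu(Z)-o(1)$. Letting $j\to\infty$ and then $\ell_0\to\infty$ proves \eqref{goal2}, and with it Theorem \ref{thm2}.

\section{Singular limits}

Since $m$ is ergodic, every quantum limit decomposes as $\mu=\eta\,m+\mu_s$, where $\eta\geq0$ is a constant and $\mu_s$ is invariant and singular.

\begin{thm}\label{thm3}
There is an absolute constant $c_2>0$ such that every quantum limit satisfies $\mu_s(Z)\leq1-c_2$.
\end{thm}

\begin{remark}
Theorem \ref{thm1} follows at once. Theorem \ref{thm2} gives $1-\mu(Z)\leq\eta/c_1$, and therefore
\begin{equation*}
c_2\leq1-\mu_s(Z)=\eta+1-\mu(Z)\leq(1+1/c_1)\,\eta .
\end{equation*}
\end{remark}

The heart of the proof is an estimate for the Fourier matrix
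\begin{equation*}
F_N=\big(N^{-1/2}e(jk/N)\big)_{0\leq j,k<N}.
\end{equation*}
Given a bounded Lipschitz function $\Psi\geq0$ on $Z$, define the weights
\begin{align*}
\wa_{z,N}(j)&=\exp\Big(-\int_0^{\log N}\Psi(zu_{j/N}a_t)\,dt\Big),\\
\wb_{w,N}(k)&=\exp\Big(-\int_0^{\log N}\Psi(wv_{k/N}a_{-t})\,dt\Big),
\end{align*}
which we also regard as diagonal matrices. They have {\em bounded distortion}: changing $j$ or $k$ by $O(1)$ changes them by a bounded factor. The same is true if $wv_{k/N}$ is multiplied on the right by a bounded lower triangular matrix.

\begin{prop}\label{propFUP}
For $0<\delta,\delta'<1$ there is $p=p(\delta,\delta')$ with the following property. Suppose that, uniformly in $z$, $w$ and $N$,
\begin{itemize}
\item[(H1)] $N^{-1}\sum_{0\leq j<N}\wa_{z,N}(j)\ll N^{-\delta}$;
\item[(H2)] $\wb_{w,N}(k)\ll\exp(-\delta\min\{h(w),\log N\})$ for $0\leq k<N$;
\item[(H3)] $\||\Omega|^{-1}1_\Omega*(\wb_{w,N}f)\|\ll N^{-\delta'}\|f\|$ for all $f\in\ell^2(\ZZ/N)$ and all $\Omega\subset\ZZ/N$ with $|\Omega|\geq N^{\delta^2/50}$.
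\end{itemize}
Then $\|\wa_{z,N}F_N\wb_{w,N}\|\leq N^{-1/p}$ for all $z,w$ and all sufficiently large $N$ of the form $2^{2^i}$.
\end{prop}

\begin{remark}
The proof studies the points $w$ at which a Schatten norm of this matrix is nearly maximal. If the norm decays too slowly, self-similarity produces many such points. On the other hand, a small displacement of $w$ distorts $\wb_w$ by a M\"obius map, and this shows that there are few.
\end{remark}

\section{Proof of Theorem \ref{thm3}}

We first prove Proposition \ref{propFUP}, in three steps. Let $p\geq4$ be large in terms of $\delta,\delta'$, let $\|\cdot\|_p$ be the Schatten norm, and let $N$ run through the numbers $2^{2^i}$. For a non-empty set $X\subset\{0,\ldots,N-1\}$ of density $\rho=|X|/N$, put
\begin{gather*}
M(z,X,w)=1_X\wa_{z,N}F_N\wb_{w,N},\qquad\scrT(z,X,w)=\rho^{-2}\|M(z,X,w)\|_p^p,\\
\scrZ(N)=N^{-2}+\sup_{z,X,w}\scrT(z,X,w)\leq2N^3 .
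\end{gather*}

\subsection*{Step 1: factorization}
Let $N=n^2$, and write the row and column indices as $nj+j'$ and $nk+k'$. With $z_j=zu_{j/n}a_{\log n}$ and $w_k=wv_{k/n}a_{-\log n}$ we have
\begin{gather*}
\wa_{z,N}(nj+j')\asymp\wa_{z,n}(j)\,\wa_{z_j,n}(j'),\qquad
\wb_{w,N}(nk+k')\asymp\wb_{w,n}(k)\,\wb_{w_k,n}(k'),\\
e\big((nj+j')(nk+k')/N\big)=e(jk'/n)\,e(j'k/n)\,e(j'k'/N).
\end{gather*}
The last factor increases Schatten norms by at most $e^{2\pi}$, as one sees by expanding it in powers of $(j'/n)(k'/n)$. Let $X^j=\{j':nj+j'\in X\}$ and $X_1=\{j:X^j\neq\emptyset\}$. Then $\|M(z,X,w)\|_p\ll\|M_2M_1\|_p$, where
\begin{equation*}
M_1=\bigoplus_kM(z,X_1,w_k),\qquad M_2=\bigoplus_{j\in X_1}M(z_j,X^j,w).
\end{equation*}
The range of $M_1$ and the domain of $M_2$ are indexed by the pairs $(j,k)$.

Call $X$ {\em uniform} if the densities of its non-empty fibres $X^j$ lie in an interval $[\rho_2/2,\rho_2]$. Every $X$ is a union of $O(\log n)$ disjoint uniform sets. Assume $X$ is uniform and let $\rho_1=|X_1|/n$, so that $\rho\asymp\rho_1\rho_2$. Put $\Sigma_i=\rho_i^2\scrZ(n)\geq n^{-4}$. Each block $M$ of $M_i$ satisfies $\|M\|_p^p\leq\Sigma_i$.

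Let $Q_2=|M_2|^{p/2}$, and let $q(j,k)$ be the diagonal entries of $Q_2^2$. Partition the pairs $(j,k)$ into $O(\log^2n)$ sets $E$ as follows. On one of them $q<n^{-20}$. On each of the others $q_0\leq q\leq2q_0$ for some $q_0\geq n^{-20}$, and for some $\sigma\leq1$ all non-empty sections $E_k=\{j:(j,k)\in E\}$ have size between $\sigma|X_1|/2$ and $\sigma|X_1|$. If $K=\{k:E_k\neq\emptyset\}$, then
\begin{equation}\label{qK}
q_0\sigma|K|\leq\frac2{|X_1|}\sum_{j\in X_1}\|M(z_j,X^j,w)\|_p^p\leq2\Sigma_2 .
\end{equation}
Let $Q_1=|M_1^*1_E|^{p/2}$, and let $q_1(j,k)$ be the diagonal entries of $Q_1^2$. They vanish off $E$.

The Araki--Lieb--Thirring inequality \cite{Ar} states that
\begin{equation*}
\tr(B^{1/2}AB^{1/2})^{st}\leq\tr(B^{s/2}A^sB^{s/2})^t\qquad(A,B\geq0,\ s\geq1,\ t>0).
\end{equation*}
We apply it with $s=p/4$ and $t=2$. Since $Q_2$ is diagonal in $j$ and $Q_1$ is diagonal in $k$,
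\begin{equation}\label{chain}
\begin{split}
\|M_21_EM_1\|_p^p&\leq\tr(Q_2Q_1)^2\leq\tr Q_2^2Q_1^2=\sum_Eq\,q_1\\
&\leq2q_0\sum_{k\in K}\|M(z,E_k,w_k)\|_p^p\leq2q_0\sigma^2|K|\Sigma_1\leq4\sigma\Sigma_1\Sigma_2 .
\end{split}
\end{equation}
The set where $q<n^{-20}$ contributes at most $n^{-18}$, which is negligible. The triangle inequality gives $\scrZ(n^2)\ll(\log n)^{3p}\scrZ(n)^2$. Hence the limit $\gamma=\lim\log\scrZ(N)/\log N$ exists. If $\gamma<-1$, the proposition follows by taking $\rho=1$. We assume from now on that $\gamma\geq-1$ and derive a contradiction.

For $\epsilon>0$ let $\scrW_\epsilon(z,X)=\{w:\scrT(z,X,w)\geq N^{\gamma-\epsilon}\}$, and put
\begin{equation*}
\vartheta=\lim_{\epsilon\to0}\limsup_{N\to\infty}\frac{\log\sup_{z,X}m(\scrW_\epsilon(z,X))}{\log N}\leq0 .
\end{equation*}
In what follows $\epsilon$ is small in terms of $p$, and $n$ is large in terms of $\epsilon$. The symbol $\lessapprox$ denotes an inequality up to a factor $n^{O(\epsilon)}$.

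If $w\in\scrW_\epsilon(z,X)$, then $w\in\scrW_{2\epsilon}(z,X')$ for one of the uniform pieces $X'$ of $X$. If $X$ itself is uniform, then for some $E$ all inequalities in \eqref{qK} and \eqref{chain} are sharp up to $n^{O(\epsilon)}$. It follows that $\sigma\gtrapprox1$, that $q_0|K|\gtrapprox\Sigma_2$, and that at scale $n$
\begin{itemize}
\item[(i)] a proportion $\gtrapprox1$ of the $k\in K$ satisfy $w_k\in\scrW_{O(\epsilon)}(z,X_1)$;
\item[(ii)] a proportion $\gtrapprox1$ of the $j\in X_1$ satisfy $w\in\scrW_{O(\epsilon)}(z_j,X^j)$.
\end{itemize}

We also record the effect of moving $w$. Let $g=v_{t_0}a_{t_1}u_{t_2}$ with $|t_i|\leq1/n$, and let $0\leq y\leq1$. Then $gv_y$ equals $v_{g\cdot y}$ times a bounded lower triangular matrix, where
\begin{equation}\label{mob}
g\cdot y=y+t_0+t_1y-t_2y^2+O(n^{-2}).
\end{equation}
In particular $\wb_{wg,n}\asymp\wb_{w,n}$.

\subsection*{Step 2: many nearly extremal points}
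We show that $\vartheta\geq-2+0.9\,\delta$. Choose a uniform $X$ and a point $w\in\scrW_\epsilon(z,X)$ at scale $N$. Then $\|M(z,X,w)\|^p\geq N^{-5}$, so (H2) implies $e^{h(w)}\ll n^{10/(p\delta)}$. For a block $M$ of $M_2$ and a basis vector $\mathbf e_k$, (H1) gives
\begin{equation*}
\langle|M|^p\mathbf e_k,\mathbf e_k\rangle\leq\|M\|^{p-2}\|M\mathbf e_k\|^2\ll\Sigma_2^{1-2/p}n^{-\delta}\leq\Sigma_2\,n^{8/p-\delta}.
\end{equation*}
Since $q_0|K|\gtrapprox\Sigma_2$, we obtain $|K|\gtrapprox n^{\delta-8/p}$.

Let $k$ be as in (i). Either the first or the second half of the columns of $M(z,X_1,w_k)$ carries at least half of its Schatten norm. Replacing $w_k$ by $w_kv_s$ shifts the column weights by $sn$, and a shift of the columns only multiplies the rows by unimodular numbers. Hence
\begin{equation*}
w_kv_sa_tu_x\in\scrW_{O(\epsilon)}(z,X_1)
\end{equation*}
for all $|t|,|x|\leq1/n$ and all $s$ in one of the intervals $[-\frac12,0]$, $[0,\frac12]$. The measure-preserving map $a_{\log n}$ sends these points to $wv_{(k+s)/n}a_tu_{nx}$. This parametrization has multiplicity $O(e^{3h(w)})$. So
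\begin{equation*}
m(\scrW_{O(\epsilon)}(z,X_1))\gtrapprox|K|\,n^{-2}e^{-3h(w)}\gtrapprox n^{-2+\delta-8/p-30/(p\delta)},
\end{equation*}
which is the required bound when $p$ is large.

\subsection*{Step 3: few nearly extremal points}
Let $\scrQ$ be the set of $g=v_{t_0}a_{t_1}u_{t_2}$ with $|t_i|\leq1/(100n)$, equipped with normalized Lebesgue measure. We claim that for uniform $X$ and any $z,w$,
\begin{equation}\label{few}
|\{g\in\scrQ:wg\in\scrW_\epsilon(z,X)\}|\leq n^{-2+\delta/2}.
\end{equation}

Let us first see that this gives a contradiction. Take any $(z,X)$ at scale $N$. By (ii) and the pigeonhole principle, there are a uniform piece $X'$ and an index $j$ such that
\begin{equation*}
\scrW'=\scrW_{2\epsilon}(z,X')\cap\scrW_{O(\epsilon)}(z_j,X'^j)
\end{equation*}
has measure $\gtrapprox m(\scrW_\epsilon(z,X))$. By Fubini's theorem,
\begin{equation*}
m(\scrW')=\int|\{g\in\scrQ:wg\in\scrW'\}|\,dm(w).
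\end{equation*}
The integrand is bounded by \eqref{few}. It vanishes unless $w\in\scrW_{O(\epsilon)}(z_j,X'^j)$, because $\wb_{wg,n}\asymp\wb_{w,n}$. Hence $2\vartheta\leq\vartheta-2+\delta/2$, contrary to Step 2.

To prove \eqref{few}, put
\begin{equation*}
\tau_g(k)=\big\lfloor n^2\big(t_0+t_1k/n-t_2(k/n)^2\big)\big\rfloor,
\end{equation*}
so that $|\tau_g(k)|<n/10$. By \eqref{mob},
\begin{equation*}
\wb_{wg,N}(nk+k')\asymp\wb_{w,n}(k)\,\wb_{w_k,n}(k'+\tau_g(k)).
\end{equation*}
We repeat Step 1 with these weights. The matrix $M_2$, and with it the sets $E$, do not depend on $g$. In the $k$th block of $M_1$ we shift the column index by $\tau_g(k)$. This multiplies row $j$ by $e(-j\tau_g(k)/n)$, and the new columns lie in $[-n,2n)$. Thus
\begin{equation*}
\|M(z,X,wg)\|_p\ll\sum_{i=-1}^1\sum_E\|M_2D_g1_EM_1^{(i)}\|_p,
\end{equation*}
where $M_1^{(i)}=\bigoplus_kM(z,X_1,w_kv_i)$ and $D_g$ is diagonal with entries $e(-j\tau_g(k)/n)$.

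Suppose \eqref{few} fails. Then one pair $(i,E)$ gives a dominant term for a set of $g$ of measure $\gg n^{-2+\delta/2}\log^{-2}n$. In this set choose $R=\lceil n^{\delta^2/50}\rceil$ elements whose coordinates $(t_1,t_2)$ are $n^{-2+\delta/5}$-separated. Define $Q_1$ and $q_1$ using $M_1^{(i)}$, and put $\Xi=q_0|K|\Sigma_1$. The chain \eqref{chain} applies with $D_gQ_1D_g^*$ in place of $Q_1$. It gives $\sigma\gtrapprox1$ and, for each of the chosen elements,
\begin{equation}\label{otoc}
\tr(Q_2D_gQ_1D_g^*)^2\gtrapprox\Sigma_1\Sigma_2\gtrapprox\Xi .
\end{equation}
Using $q_0\geq n^{-20}$, $\Sigma_1\geq n^{-4}$ and H\"older's inequality, we also have
\begin{equation}\label{three}
\sum_Eq\,q_1\leq2\Xi,\quad\sum_Eq^{1-2/p}q_1\leq2n^{40/p}\Xi,\quad\sum_Eq\,q_1^{1-2/p}\leq2n^{10/p}\Xi .
\end{equation}

We now bound the average of \eqref{otoc} over the $R$ elements. Let $Q_1(k)$ and $Q_2(j)$ denote the blocks of $Q_1$ and $Q_2$. Put
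\begin{equation*}
\beta_{kl}(j)=Q_2(j)_{kl},\qquad\xi_g=\tau_g(k)-\tau_g(l),\qquad E_\xi(j)=e(j\xi/n).
\end{equation*}
Writing out the trace shows that it is at most $\sum_{k,l}I_g(k,l)$, where
\begin{equation*}
I_g(k,l)=\sum_j|\beta_{kl}(j)|\,\big|\langle E_{\xi_g}Q_1(l)\mathbf e_j,\ \overline{\beta_{kl}}\,Q_1(k)\mathbf e_j\rangle\big| .
\end{equation*}
Set $J(k,l)=\sum_j|\beta_{kl}(j)|^2q_1(j,k)$. By Cauchy--Schwarz,
\begin{equation}\label{CS}
I_g(k,l)\leq J(k,l)^{1/2}J(l,k)^{1/2},\qquad\sum_{k,l}J(k,l)=\sum_Eq\,q_1 .
\end{equation}
Call $(k,l)$ {\em good} if the $R$ integers $\xi_g$ are distinct, and {\em bad} otherwise.

{\em Bad pairs.} Fix $k$ and two of the elements $g\neq g'$. Up to $O(1)$, the difference $\xi_g-\xi_{g'}$ is a quadratic polynomial in $l/n$ with a non-constant coefficient $\gg n^{\delta/5}$. So the bad $l$ lie in $O(R^2)$ intervals $\mathcal I$ of length $n^{1-\delta/10}$.

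On any block of $L\asymp n^{\delta/10}$ consecutive rows, $\wa_{z_j,n}$ is bounded by a weight $\wa_{z',L}$, because $\Psi\geq0$. Apply the large sieve inequality to one row from each block, and then (H1). This gives $\|M1_{\mathcal I}\|^2\ll n^{-\delta^2/10}$ for $M=M(z_j,X^j,w)$. Since $Q_2(j)=M^*M|M|^{p/2-2}$, H\"older's inequality yields
\begin{equation*}
\sum_{l\in\mathcal I}|\beta_{kl}(j)|^2\leq\|M1_{\mathcal I}\|^2\langle|M|^{p-2}\mathbf e_k,\mathbf e_k\rangle\ll n^{-\delta^2/10}q(j,k)^{1-2/p}.
\end{equation*}
By \eqref{three} and \eqref{CS}, the bad pairs contribute $\ll R\,n^{-\delta^2/20+20/p}\,\Xi$.

{\em Good pairs.} Let $M=M(z,E_l,w_lv_i)$, which is $F_n\wb$ multiplied on the left by a diagonal contraction, where $\wb=\wb_{w_lv_i,n}$. We have $Q_1(l)\mathbf e_j=Mf$ with
\begin{equation*}
f=M^*|M^*|^{p/2-2}\mathbf e_j,\qquad\|f\|^2\leq q_1(j,l)^{1-2/p}.
\end{equation*}
Multiplying $F_n\wb f$ by $E_\xi$ translates $\wb f$ by $\xi$, and the $\xi_g$ are distinct modulo $n$. So Plancherel's identity and (H3), applied to $|f|$, give for any vector $f'$
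\begin{equation*}
\frac1R\sum_g|\langle E_{\xi_g}Q_1(l)\mathbf e_j,f'\rangle|\ll n^{-\delta'}\|f\|\,\|f'\| .
\end{equation*}
By Cauchy--Schwarz and \eqref{three}, the good pairs contribute on average
\begin{equation*}
\ll n^{-\delta'}\Big(\sum_Eq\,q_1^{1-2/p}\Big)^{1/2}\Big(\sum_Eq\,q_1\Big)^{1/2}\ll n^{-\delta'+5/p}\,\Xi .
\end{equation*}

Altogether the average of the traces in \eqref{otoc} is $\ll(n^{-0.03\delta^2}+n^{-\delta'})n^{20/p}\,\Xi$. For $p$ large and $\epsilon$ small this contradicts \eqref{otoc}. This proves \eqref{few} and Proposition \ref{propFUP}.

\subsection*{Choice of the weight}
Fix $\epsilon_0>0$. We construct a function $\Psi$ satisfying (H1)--(H3) which is very small on most of $\mu_s$.

Almost every point with respect to $\mu_s$ fails to be generic for $m$ in both time directions. Choose a compact set $\scrK$ of such points with $\mu_s(Z-\scrK)<\epsilon_0$. Forward genericity is invariant under $a_t$ and $v_y$, so by Fubini's theorem almost every point of every unstable horocycle is forward generic. The same holds backwards on stable horocycles. Thus $\scrK$ meets each horocycle in a null set. By Dini's theorem there is a Lipschitz function $\psi:Z\to[0,1]$ which vanishes on $\scrK$, equals $1$ outside a compact set, and has mean at least $0.9$ on every horocycle arc of length at least $1$.

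Take $D_1$ large with $e^{D_1}$ an integer, and put $\psi_0=(\psi-\frac12)/D_1$ and $\delta=1/(5D_1)$. By convexity, $\exp(-\int_0^{D_1}\psi_0(zu_xa_t)\,dt)$ has mean at most $e^{1/2}(0.1+0.9/e)<0.72$ over $x\in[0,1]$. We iterate this over consecutive time intervals of length $D_1$. The distortion costs a factor $e^{O(1/D_1)}$ at each step, and we obtain
\begin{equation}\label{moment}
\int_0^1\exp\Big(-\int_0^s\psi_0(zu_xa_t)\,dt\Big)dx\ll e^{-\delta s}
\end{equation}
uniformly in $z$ and $s\geq0$. The same holds with $v_x,a_{-t}$ in place of $u_x,a_t$.

For a bounded Lipschitz function $f$, write
\begin{equation*}
[f]_T(z)=\max\Big\{0,\frac1{2T}\int_{-T}^Tf(za_t)\,dt\Big\}.
\end{equation*}
Along any orbit segment, the integral of $[f]_T$ is at least that of $f$ minus $O(T)$. Moreover $[f]_T\to0$ as $T\to\infty$ at almost every point where the ergodic average of $f$ is negative.

The ergodic average of $\psi_0$ is negative outside a set of $\mu_s$-measure at most $2\epsilon_0$. Put $\epsilon_1=\delta^3/400$. We can therefore fix $T$, and an invariant set $Z'$ with $\mu_s(Z-Z')\leq3\epsilon_0$, such that both $\psi_0$ and $[\psi_0]_T-\epsilon_1/2$ have negative ergodic averages on $Z'$. Define
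\begin{equation*}
\Psi=[\psi_0]_{T'}+\big[[\psi_0]_T-\epsilon_1/2\big]_{T'} .
\end{equation*}
Then $\int_{Z'}\Psi\,d\mu_s\to0$ as $T'\to\infty$. Property (H1) follows from \eqref{moment}. Property (H2) holds because $\Psi\geq\delta$ outside a compact set.

We verify (H3) with an exponent $\delta'$ that does not depend on $T'$. For this we use the following part of Shmerkin's inverse theorem \cite[Theorem 2.1]{Sh}.

\smallskip
{\em Given $\varepsilon>0$ and $D_0$, there are $D\geq D_0$ and $\varepsilon'>0$ such that the following holds for large $\ell$. Let $f,\nu$ be probability measures on $\{0,\ldots,2^{\ell D}-1\}$ with $\|f*\nu\|_2\geq2^{-\varepsilon'\ell D}\|f\|_2$. Then the support of $f$ has a non-empty subset which, after a translation, forms a tree of $2^D$-adic intervals in which every vertex at level $s$ has the same number $R_s$ of children, and
\begin{equation*}
D\,\#\{s:R_s\geq2^{(1-\varepsilon)D}\}\geq\log_2\|\nu\|_2^{-2}-\varepsilon\ell D .
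\end{equation*}}

Let $Y$ be the set of $0\leq k<N$ with
\begin{equation*}
\int_0^{\log N}[\psi_0]_T(wv_{k/N}a_{-t})\,dt\leq\epsilon_1\log N .
\end{equation*}
Outside $Y$ we have $\wb_{w,N}\ll N^{-\epsilon_1/2}$. So it suffices to bound $\|f*\nu\|_2$ for $f\geq0$ supported on $Y$ and $\nu$ uniform on $\Omega$. At the cost of a factor $\sqrt2$ we may convolve in $\ZZ$.

Take $\varepsilon=\delta^2/100$, take $D_0$ large in terms of $[\psi_0]_T$, and let $\ell$ be minimal with $2^{\ell D}\geq N$. If the hypothesis of the inverse theorem holds, we obtain a tree in $Y$ in which a proportion at least $\delta^2/100-o(1)$ of the levels have $R_s\geq2^{(1-\varepsilon)D}$. Each level corresponds to a time interval of length $D'=D\log2$. By \eqref{moment} and bounded distortion, only $O(2^{(1-\delta/2)D})$ children of a given vertex contain a point for which the integral of $[\psi_0]_T$ over this time interval is at most $\delta D'/2$. As $D$ is large, we can avoid these children at each of the levels just mentioned. This leads to a point of $Y$ whose total integral is at least $(\delta^3/200-o(1))\log N$, which is impossible. Hence (H3) holds with $\delta'=\frac12\min\{\epsilon_1,\varepsilon'\}$.

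\subsection*{Conclusion}
Let $p=p(\delta,\delta')$, and choose $T'$ so that $\int_{Z'}\Psi\,d\mu_s\leq\epsilon_0/(4p)$. For large $N=2^{2^i}$ consider the open set
\begin{equation*}
\scrF=\Big\{z:\int_0^{\log N}\Psi(za_t)\,dt<\frac{\log N}{4p}\Big\}.
\end{equation*}
By invariance and Markov's inequality, $\mu(\scrF)\geq\mu_s(Z)-4\epsilon_0$.

Apply Proposition \ref{propUP} with $\scrP=\scrF$, $\alpha=r^{-9/10}$ and $\kappa=r^{-1/10}$. To bound the operator norm we use Lemma \ref{lemOp}(ii) with $d=1/N$ and $L=N^{1/(10p)}$. We then cut each $I\times J$ into $O(L^2)$ boxes of the form $[x_0,x_0+1]\times[y_0,y_0+\pi N]$.

Since $\partial_x\partial_yS\to-2$ uniformly as $r\to\infty$, the kernel of $\scrB$ on such a box equals $e^{-2i(x-x_0)(y-y_0)}+o(1)$, up to unimodular functions of $x$ and of $y$. Write $x=x_0+(j+s)/N$ and $y=y_0+\pi(k+t)$ with $0\leq s,t<1$. For fixed $s,t$ this kernel is $e(-jk/N)$, up to unimodular functions of $j$ and of $k$. Put
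\begin{equation*}
z'=zu_{x_0},\qquad w=za_{-\log r}v_{y_0}a_{\log(\pi N)} .
\end{equation*}
If $x\in X_z^*$ and $y\in Y_z^*$, then $\wa_{z',N}(j)\gg N^{-1/(4p)}$ and $\wb_{w,N}(k)\gg N^{-1/(4p)}$. By Proposition \ref{propFUP}, each box therefore contributes $O(N^{-1/(2p)})+o(1)$. Hence
\begin{equation*}
\limsup_{r\to\infty}\ \sup_z\|1_{Y_z}\scrB1_{X_z}\|\ll N^{-1/(10p)} .
\end{equation*}
As $\scrF$ is open, Proposition \ref{propUP} gives in the limit
\begin{equation*}
\mu(\scrF)\leq C(1-\mu(\scrF))+O(N^{-1/(5p)}).
\end{equation*}
Letting $N\to\infty$ and then $\epsilon_0\to0$, we obtain $\mu_s(Z)\leq C/(1+C)$. This proves Theorem \ref{thm3}, and hence Theorem \ref{thm1}.

\end{document}
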